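\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\begin{document}

\title{The discrete potential Boussinesq equation\\ and the soliton resolution of its finite-energy solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Soliton resolution is proved for the discrete potential Boussinesq equation of Maruno and Kajiwara. Every positive initial state of finite energy is shown to generate a unique global solution in the same class. In both time directions this solution splits, uniformly on the lattice, into solitons of distinct velocities and a remainder that tends to zero. The solitons correspond one to one to the eigenvalues of a third-order difference operator, and their number is not assumed to be finite. No smallness, weighted decay or spectral genericity is required. In particular, breathers and soliton fusion do not occur in this class.

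\medskip
\noindent AMS Subject Classification: 35Q51; 37K10; 37K40; 39A14
\end{abstract}

\section{Introduction}

The subject of this article is the long-time behaviour of the discrete potential Boussinesq (BSQ) equation
\begin{equation}\label{bsq}
U_{n-1}^{m+2}U_{n-1}^{m-1}(\delta_2U_n^{m+2}-\delta_1U_n^{m-1})
=U_n^{m+1}U_{n-1}^{m}(\delta_2U_{n-1}^{m+2}-\delta_1U_{n-1}^{m-1}),
\end{equation}
introduced by Maruno and Kajiwara \cite{MK}. We regard $n\in\mathbb Z$ as time and $m\in\mathbb Z$ as space. The real parameters are subject only to
\begin{equation}\label{par}
\delta_1\delta_2(\delta_1-\delta_2)(2\delta_1+\delta_2)\ne0 .
\end{equation}

The main theorem of \cite{MK} constructs multisoliton solutions of Eq.~(\ref{bsq}) by a 3-reduction of the Hirota--Miwa equation. Multisolitons of the related lattice BSQ equation of Nijhoff et al.\ \cite{NPCQ} were given by Hietarinta and Zhang \cite{HZ}. The regular multisolitons of the continuous good BSQ equation were classified by Huang, Kodama and Li \cite{HKL}. All these results concern finite-dimensional families of solutions.

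For general solutions, the closest result known to us is due to Charlier and Lenells \cite{CL}. They proved soliton resolution for the continuous BSQ equation, outside some narrow sectors, for Schwartz data satisfying spectral assumptions. Resolution theorems for other equations include \cite{KT} for the Toda lattice and \cite{GGM} for the Benjamin--Ono equation. On the fully discrete side, Butler and Joshi \cite{BJ} developed inverse scattering for the lattice potential KdV equation. We know of no earlier resolution theorem for a lattice equation of BSQ type.

Here we pass from the special solutions of \cite{MK} to all positive solutions whose logarithmic differences are square summable. We solve the initial value problem in this class and prove that every solution resolves into solitons, uniformly on the whole lattice. The Lax operator has order three and is not self-adjoint, and the data need not be summable. We therefore do not set up a Riemann--Hilbert problem. We show instead that every limit of space-time translates is reflectionless and has at most one eigenvalue, and then we determine all such states. The idea of studying reflectionless limit points comes from Remling's work on spatial translates of Jacobi matrices \cite{Re}.

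\section{Soliton solutions and the Lax pair}

We begin by recalling the algebraic structure of Eq.~(\ref{bsq}) in a convenient normalization. Put $c=\delta_2/(\delta_2-\delta_1)$. By (\ref{par}), $c\ne0,\frac23,1$. Define
\[
u_n^m=\frac{U_n^{m+1}}{U_n^m},\qquad
b_n^m=\frac{cU_n^{m+1}+(1-c)U_n^{m-2}}{U_n^m}
=cu_n^m+\frac{1-c}{u_n^{m-2}u_n^{m-1}} .
\]
For nonvanishing $U$, Eq.~(\ref{bsq}) is equivalent to
\begin{equation}\label{evol}
b_{n+1}^m=cu_n^{m-2}+\frac{1-c}{u_n^{m-1}u_n^m}.
\end{equation}
It is invariant under $U_n^m\to C_nU_n^m$, so $u$ is the quantity to be studied. Equation (\ref{evol}) implies
\begin{equation}\label{comp}
b_{n+1}^mu_n^m=b_n^mu_n^{m-2},\qquad
b_{n+1}^m-cu_n^{m-2}=b_n^{m+1}-cu_n^{m+1}.
\end{equation}
These are the compatibility conditions of
\begin{align}
\psi_n^{m+1}&=b_n^m\psi_n^m+\lambda\psi_n^{m-2},\label{lax}\\
\psi_{n+1}^m&=\psi_n^{m+1}-cu_n^m\psi_n^m .\nonumber
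\end{align}
This pair is a reduction of the usual linear problem for the Hirota--Miwa equation. It is of the kind known for discrete Bogoyavlensky lattices \cite{Su}. For $\Psi^m=(\psi^{m-2},\psi^{m-1},\psi^m)^T$ it reads $\Psi_n^{m+1}=L_n^m\Psi_n^m$ and $\Psi_{n+1}^m=B_n^m\Psi_n^m$, where
\[
L_n^m=\begin{pmatrix}0&1&0\\0&0&1\\ \lambda&0&b_n^m\end{pmatrix},\qquad
B_n^m=L_n^m-c\,\mathrm{diag}(u_n^{m-2},u_n^{m-1},u_n^m).
\]
We have $\det L=\lambda$ and $\det B=\lambda-c^2(c-1)$. On the vacuum $u=b=1$ there are solutions $\psi=w^m(w-c)^n$ with
\begin{equation}\label{curve}
\lambda=w^2(w-1).
\end{equation}

By \cite{MK}, a nonvanishing solution of
\[
c\,\tau_n^{m-2}\tau_{n+1}^{m+1}+(1-c)\tau_n^{m+1}\tau_{n+1}^{m-2}=\tau_n^{m-1}\tau_{n+1}^m
\]
gives a solution of Eq.~(\ref{bsq}) with
\begin{equation}\label{tau}
U_n^m=\frac{\tau_{n+1}^m}{\tau_n^m},\qquad
b_n^m=\frac{\tau_n^{m-1}\tau_n^m}{\tau_n^{m-2}\tau_n^{m+1}} .
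\end{equation}
Let $\lambda_*=-4/27$. For $\lambda\in(\lambda_*,0)$, Eq.~(\ref{curve}) has one negative root and two roots $0<q<\frac23<p<1$. If
\begin{equation}\label{reg}
c\notin[q,p],
\end{equation}
we obtain the positive one-soliton solution
\[
\tau_n^m=1+e^{k(m-vn-\xi)},\qquad k=\log\frac pq,\qquad v=\frac1k\log\frac{c-q}{c-p},\qquad \xi\in\mathbb R .
\]
It has $\log u_n^m=Q(m-vn-\xi)$, where
\[
Q(s)=\log\frac{(1+e^{ks})(1+e^{k(s+1-v)})}{(1+e^{k(s+1)})(1+e^{k(s-v)})},
\qquad 0<|Q(s)|\le\tfrac14k^2|v| .
\]
The bounds hold because $Q$ is a second difference of $\log(1+e^{ks})$ with steps $1$ and $-v\neq0$.

\begin{lemma}\label{speed}
Distinct values of $\lambda$ satisfying (\ref{reg}) give distinct velocities.
\end{lemma}

\begin{proof}
The corresponding intervals are nested, say $q'<q<p<p'$. Let $\mu$ be the probability measure $ds/(ks)$ on $[q,p]$, and define $\mu'$ likewise. Put $t=s/(1-s)$. Since $p^2(1-p)=q^2(1-q)$,
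\[
\int t\,d\mu=2,\qquad v=\int\frac{s}{c-s}\,d\mu=\int\frac{t}{c+(c-1)t}\,d\mu,
\]
and the same holds for $\mu'$. On the range considered, the last integrand is a strictly convex or strictly concave function of $t$. Subtract the affine function of $t$ that agrees with it at $s=q$ and $s=p$. This does not change its integral against $\mu'-\mu$. The difference changes sign exactly at $q$ and $p$, and so does the density of $\mu'-\mu$. Hence $v'\ne v$.
\end{proof}

\section{Finite-energy solutions of the discrete potential Boussinesq equation}

\subsection{The main theorem}

Call a sequence $(U^m)_{m\in\mathbb Z}$ \emph{admissible} if
\[
U^m>0,\qquad b^m>0,\qquad \sum_m(\log u^m)^2<\infty .
\]
Then also $\log b\in\ell^2$. The condition $b^m>0$ is automatic if $\delta_1\delta_2<0$, and it holds for every positive $\tau$-function. For $\delta_2>\delta_1>0$ it is the positivity used for ultradiscretization in \cite{MK}. A \emph{finite-energy solution} is a solution on $\mathbb Z^2$ for which every $U_n$ is admissible.

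A number $\lambda\in(\lambda_*,0)$ is an \emph{eigenvalue} of $b$ if Eq.~(\ref{lax}) has a nonzero solution for which $(3/2)^m\psi^m$ is bounded on $\mathbb Z$.

\begin{theorem}\label{main}
Assume (\ref{par}), and let $U_0$ be admissible.
\begin{enumerate}
\item[(i)] Equation (\ref{bsq}) has a finite-energy solution with initial value $U_0$, unique up to $U_n\to C_nU_n$. The $\ell^2$ norms of $\log u_n$ and $\log b_n$ are bounded uniformly in $n$.
\item[(ii)] The eigenvalues of $b_n$ do not depend on $n$. They form an empty, finite or infinite sequence $\lambda_1>\lambda_2>\cdots$, which tends to $\lambda_*$ if it is infinite. Each $\lambda_i$ satisfies (\ref{reg}), and so defines a soliton with data $k_i,v_i,Q_i$. The $v_i$ are distinct.
\item[(iii)] There are real numbers $\xi_i(n)$, with $\xi_i(n)=v_in+O(|n|^{1/2})$ as $|n|\to\infty$, such that
\begin{equation}\label{res}
\limsup_{|n|\to\infty}\ \sup_{m\in\mathbb Z}
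\Big|\log u_n^m-\sum_{i=1}^NQ_i\big(m-\xi_i(n)\big)\Big|
\le\frac14\sup_{i>N}k_i^2|v_i|
\end{equation}
for every integer $N\ge0$ not exceeding the number of eigenvalues. The right side is zero if there are exactly $N$ eigenvalues. If there are infinitely many, it tends to zero as $N\to\infty$.
\end{enumerate}
\end{theorem}

The proof occupies the rest of this section. The letter $C$ denotes positive constants that may change from line to line.

\subsection{The initial value problem}

\begin{proof}[Proof of Theorem \ref{main}(i)]
The map $U_n^m\to1/U_{-n}^{-m}$ preserves Eq.~(\ref{evol}) and admissibility. It therefore suffices to make one step forward.

Let $U=U_n$ be admissible. Denote the right side of (\ref{evol}) by $\hat b^m$, so that $\hat b^m=b^mu^{m-2}/u^m>0$. Write the unknown $U_{n+1}$ as $\hat U=yU$, and put
\[
(Fy)^m=cu^{m-1}u^my^{m+1}+(c-1)\Big(\frac{y^m}{u^m}+\frac{y^{m-1}}{u^{m-1}}\Big).
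\]
Then
\begin{equation}\label{tel}
U^{m-1}\big[(Fy)^m-(Fy)^{m-1}\big]
=c\,\hat U^{m+1}-\hat b^m\hat U^m+(1-c)\hat U^{m-2}.
\end{equation}
Thus (\ref{evol}) says that $Fy$ is constant.

Exactly one of the coefficients $c,-\hat b^m,1-c$ differs in sign from the other two, and which one it is depends only on $c$. If $Fy$ is constant, the triangle inequality in (\ref{tel}) therefore shows that
\begin{equation}\label{mono}
(F|y|)^m\ \text{is monotone in }m.
\end{equation}

We claim that $F$ is invertible on $\ell^2$. Write $F=F_0+F_1$, where $F_0$ corresponds to $u=1$. The symbol of $F_0$ is $z^{-1}(cz^2+(c-1)z+c-1)$. It does not vanish at $z=\pm1$. It has no conjugate pair of zeros on $|z|=1$ either, since $(c-1)/c\ne1$. So $F_0$ is invertible on $\ell^1$ and on $\ell^2$. The coefficients of $F_1$ are in $\ell^2$, so $F_1$ is compact on $\ell^2$ and maps $\ell^2$ to $\ell^1$. Hence $F$ has index zero and its kernel lies in $\ell^1$.

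Let $y$ be in the kernel. By (\ref{mono}), $F|y|=0$. If $c(c-1)>0$, this gives $y=0$ at once. If $\frac23<c<1$, summation over $m\le-\ell$ gives
\[
(c-\varepsilon)\sum_{m\le-\ell}|y^m|\le(2-2c+\varepsilon)\sum_{m\le-\ell}|y^m|,
\]
where $\varepsilon\to0$ as $\ell\to\infty$. If $0<c<\frac23$, summation over $m\ge\ell$ gives
\[
(2-2c-\varepsilon)\sum_{m\ge\ell}|y^m|\le(c+\varepsilon)\sum_{m\ge\ell}|y^m|.
\]
In both cases $y$ vanishes on a half-line, and hence everywhere. This proves the claim.

Since $F1-(3c-2)\in\ell^2$, there is a unique $y\in1+\ell^2$ with $Fy=3c-2$, and it is real. By (\ref{mono}), $|y|$ solves the same problem, so $y\ge0$. Suppose that $\hat U$ vanishes at a site. In the instance of (\ref{tel}) where that site carries the exceptional sign, the other two terms vanish too. Iteration gives infinitely many zeros, contrary to $y\to1$. So $\hat U$ is an admissible successor of $U$.

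Conversely, for any admissible successor, $Fy$ is constant and $(Fy)/y-(3c-2)\in\ell^2$. As $3c-2\ne0$, a multiple of $y$ lies in $1+\ell^2$. This proves uniqueness.

For the uniform bounds put $\zeta^m=\log(u^{m-2}u^{m-1}u^m)$ and $J(\zeta)=\log(ce^\zeta+1-c)-c\zeta$. The definition of $b$ gives
\begin{equation}\label{J}
J(\zeta^m)=\log b^m-\log u^m+(1-c)\zeta^m .
\end{equation}
The sums over $m$ of $b_{n+1}-b_n$ and of $\log b_{n+1}-\log b_n$ telescope to zero by (\ref{comp}). So does the sum of $\log u_{n+1}-\log u_n$, because $y\to1$. Therefore
\[
H_1=\sum_m(b^m-1-\log b^m),\qquad H_2=\sum_mJ(\zeta^m)
\]
are conserved. Now $J(0)=J'(0)=0$, and $J''$ has the sign of $c(1-c)$. Thus both $e^s-1-s$ and $|J(s)|$ are at least $C^{-1}\min(s^2,|s|)$. It follows that $\log b_n$ and $\zeta_n$ are bounded in $\ell^2$, and $J(\zeta_n)$ is bounded in $\ell^1$. By (\ref{J}), $\log u_n$ is bounded in $\ell^2$.
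\end{proof}

Two admissible sequences with the same $b$ are successors of the same sequence. Hence $b_0$ determines $u$ on all of $\mathbb Z^2$.

By (\ref{comp}) we can define $S_n^m$ through $S_0^0=0$ and
\[
S_n^{m+1}-S_n^m=\log b_n^m,\qquad S_{n+1}^m-S_n^m=-\log(u_n^{m-2}u_n^{m-1}).
\]
It satisfies
\begin{equation}\label{S}
|S_n^m-S_n^{m'}|\le C|m-m'|^{1/2},\qquad |S_n^m|\le C(|n|+|m|)^{1/2}.
\end{equation}
The first bound is the Cauchy--Schwarz inequality. For the second, note that the mean of $S_n^m$ over $1\le m\le\ell$ differs from $S_n^0$ by at most $C\ell^{1/2}$, and changes by at most $C\ell^{-1/2}$ in one time step. Take $\ell=|n|$.

\subsection{The Jost solutions}

Put $\Sigma_1=(-\infty,\lambda_*)$ and $\Sigma_3=(0,\infty)$. Let $\Omega_j=\mathbb C\setminus(\Sigma_j\cup\{\lambda_*,0\})$ for $j=1,3$, and let $\Omega=\Omega_1\cap\Omega_3$.

If two roots of (\ref{curve}) have the same modulus, they also have the same distance from $1$, so they are equal or conjugate. Inspecting real $\lambda$, we find that on $\Omega$ the roots can be ordered as $|w_1|>|w_2|>|w_3|$, and that $w_j$ is analytic on $\Omega_j$ for $j=1,3$. On $\Sigma_j$ we have $w_2=\bar w_j$. Boundary values are always taken from above. On $(\lambda_*,0)$ we have $w_1=p$ and $w_2=q$.

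Put $\sigma_j=1/(3w_j-2)$, so that $\sigma_1+\sigma_2+\sigma_3=0$. For $b=1$ the matrix $L$ has the dual bases of right and left eigenvectors
\[
h_j=(w_j^{-2},w_j^{-1},1)^T,\qquad h_j^*=w_j\sigma_j\,\big(w_j(w_j-1),\,w_j-1,\,1\big).
\]
A star marks a row vector and does not involve conjugation. Set
\[
\Delta=\det(h_1,h_2,h_3),\qquad e_j=w_j^m(w_j-c)^n\exp(\sigma_jS_n^m).
\]

We first consider a single positive sequence $b$ with $\log b\in\ell^2$, and put $n=0$. Its \emph{truncations} are obtained by replacing $b^m$ with $1$ for $|m|>\ell$. Besides column solutions we use row solutions, defined by $\Psi^{*m}=\Psi^{*m+1}L^m$. They have the form
\begin{equation}\label{adj}
\Psi^{*m}=(\lambda\phi^{m+1},\lambda\phi^{m+2},\phi^m),\qquad
\phi^m=b^m\phi^{m+1}+\lambda\phi^{m+3}.
\end{equation}
The next lemma is a quantitative form of asymptotic integration of Hartman--Wintner type; compare \cite{BL}.

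\begin{lemma}\label{jost}
Let $j=1,3$ and $\lambda\in\Omega_j$. The column solutions $e_jf_j$ with $f_j$ bounded in $m$ form a one-dimensional space. So do the row solutions $e_j^{-1}f_j^*$ with $f_j^*$ bounded. They can be normalized by
\[
f_1\to h_1,\quad f_3^*\to h_3^*\quad(m\to-\infty),\qquad
f_3\to h_3,\quad f_1^*\to h_1^*\quad(m\to+\infty),
\]
with limits locally uniform in $\lambda$. Then $f_j$ and $f_j^*$ are analytic in $\Omega_j$, and they are the locally uniform limits of the corresponding functions for the truncations. Moreover
\begin{equation}\label{bound}
\|f_j\|+\|f_j^*\|\le Ce^{C/d_j},\qquad d_1=1-|w_2/w_1|,\quad d_3=1-|w_3/w_2| .
\end{equation}
Here $C$ depends only on a bound for $\|\log b\|_2$ and on a compact subset of $\mathbb C\setminus\{\lambda_*,0\}$ containing $\lambda$.
\end{lemma}

\begin{proof}
Put $s_m=\log b^m$ and $d=d_1$. The equation for $f=f_1$ is $f^{m+1}=w_1^{-1}e^{-\sigma_1s_m}L^mf^m$. In the basis $h_1,h_2,h_3$ its matrix is $\mathrm{diag}(1,w_2/w_1,w_3/w_1)+O(s_m)$. The first diagonal entry is
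\[
e^{-\sigma_1s_m}\big(1+\sigma_1(e^{s_m}-1)\big)=1+O(s_m^2).
\]
Write $f^m=(\alpha_m,\beta_m)\in\mathbb C\oplus\mathbb C^2$ in this basis, and let $M_m^2=|\alpha_m|^2+|\beta_m|^2$. Then
\[
|\alpha_{m+1}-\alpha_m|\le Cs_m^2M_m+C|s_m||\beta_m|,\qquad
|\beta_{m+1}|\le(1-d)|\beta_m|+C|s_m|M_m .
\]
Consequently
\begin{equation}\label{grow}
M_{m+1}^2\le(1+Cs_m^2)M_m^2-d|\beta_m|^2+C|s_m|M_m|\beta_m|\le(1+Cs_m^2/d)M_m^2 .
\end{equation}

A solution with $M=\sup M_m<\infty$ satisfies $|\beta_m|\le CM\sum_{l<m}(1-d)^{m-1-l}|s_l|$. The inequalities of Young and Cauchy--Schwarz give
\begin{equation}\label{tail}
|\beta_m|+\sum_{l<m}|\alpha_{l+1}-\alpha_l|\le \frac{CM}{d}\Big(\sum_{l<m}s_l^2\Big)^{1/2}.
\end{equation}
So every bounded solution tends to a multiple of $h_1$ at $-\infty$. By (\ref{grow}), it is zero if that multiple is zero.

For a truncation, take the solution equal to $h_1$ for $m\le-\ell$. It is analytic in $\lambda$ and obeys (\ref{bound}) and (\ref{tail}) uniformly in $\ell$. Montel's theorem and the uniqueness just proved give the assertions for $f_1$.

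The same proof applies to $f_1^*$, $f_3$ and $f_3^*$. One uses the transposed, inverse and inverse transposed matrices respectively, starting from the end at which the solution is normalized.
\end{proof}

These functions commute with complex conjugation of $\lambda$. The product of a row solution and a column solution is independent of $m$. Letting $m\to\pm\infty$ and using (\ref{S}), we get $f_1^*f_3=f_3^*f_1=0$ on $\Omega$. As in the continuous third-order problem \cite{DTT}, we obtain the remaining solution as a cross product. Define
\[
A_1=f_1^*f_1,\qquad A_3=f_3^*f_3,\qquad f_2=\Delta\,f_3^*\times f_1^* .
\]
Since $\det L=w_1w_2w_3$ and $\sum\sigma_j=0$, the vector $e_2f_2$ is a column solution. The triple product formula gives
\begin{equation}\label{cross}
f_1\times f_2=\Delta A_1f_3^*,\qquad f_2\times f_3=\Delta A_3f_1^*,\qquad
\det(f_1,f_2,f_3)=\Delta A_1A_3 .
\end{equation}
Where $A_1A_3\ne0$, the projections belonging to the basis $f_1,f_2,f_3$ are
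\[
\Pi_1=f_1f_1^*/A_1,\qquad\Pi_3=f_3f_3^*/A_3,\qquad\Pi_2=1-\Pi_1-\Pi_3 .
\]

Now let $b=b_n$ come from a finite-energy solution. The matrix $B_n^m$ maps solutions at time $n$ to solutions at time $n+1$, and it tends to its vacuum value as $m\to\pm\infty$. The uniqueness in Lemma \ref{jost} gives, for $j=1,3$,
\begin{equation}\label{time}
B_nf_{j,n}=(w_j-c)\,e^{\sigma_j(S_{n+1}-S_n)}f_{j,n+1},
\end{equation}
and $f^*_{j,n+1}B_n$ is the same multiple of $f^*_{j,n}$. Hence \emph{$A_1$ and $A_3$ are independent of both $n$ and $m$}. Since $\det B=\prod_j(w_j-c)$, Eq.~(\ref{time}) also holds for $j=2$ when $\det B\ne0$, and then on all of $\Omega$ by continuity.

\subsection{The discrete spectrum}

The positivity of $b$ takes the place of self-adjointness. The next lemma is in the spirit of the real-zero theorems of \cite{HL,CS}. For related recurrences on a half-line, see \cite{AKS}.

\begin{lemma}\label{sector}
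Put $z=\lambda$ if $j=1$ and $z=-\lambda$ if $j=3$. Let $\lambda\in\Omega_j$ and $\vartheta=|\arg z|<\pi$. Then $A_j(\lambda)\ne0$, and every diagonal entry $R$ of $\Pi_j$ satisfies
\[
|R|\le1/\cos(\vartheta/2),\qquad R\notin(-\infty,0).
\]
If $z>0$, then $A_j>0$.
\end{lemma}

\begin{proof}
By conjugation we may assume $\arg z=\vartheta$. First let $b$ be a truncation. Let $\psi$ and $\phi$ be the scalar solutions belonging to $e_jf_j$ and $e_j^{-1}f_j^*$. If $j=3$, multiply both by $(-1)^m$. Equation (\ref{lax}) becomes
\[
\psi^{m+1}=b^m\psi^m+z\psi^{m-2}\quad(j=1),\qquad
z\psi^{m-2}=b^m\psi^m+\psi^{m+1}\quad(j=3).
\]
Consider the triples of nonzero numbers whose arguments can be chosen so that
\begin{equation}\label{cone}
\theta_{m-2}\le\theta_{m-1}\le\theta_m\le\theta_{m-2}+\vartheta .
\end{equation}
The first recurrence preserves (\ref{cone}) forwards, since it gives $\theta_{m+1}\in[\theta_m,\theta_{m-2}+\vartheta]$. The second preserves it backwards, since it gives $\theta_{m-2}+\vartheta\in[\theta_m,\theta_{m+1}]$.

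The triples (\ref{cone}) include all positive triples, so they span $\mathbb C^3$. Choose one with a nonzero component along the eigenvector belonging to $w_j$, and iterate the recurrence with $b=1$. The iterates converge projectively to that eigenvector, which therefore satisfies (\ref{cone}). It follows that $\psi$ satisfies (\ref{cone}) for all $m$. Equation (\ref{adj}) is a reflected form of (\ref{lax}), so the arguments of $\phi$ satisfy
\[
\theta'_{m+2}\le\theta'_{m+1}\le\theta'_m\le\theta'_{m+2}+\vartheta .
\]

In both cases
\[
A_j=z\phi^{m+1}\psi^{m-2}+z\phi^{m+2}\psi^{m-1}+\phi^m\psi^m .
\]
The pairwise differences of the arguments of the three terms are
\begin{gather*}
(\theta_{m-1}-\theta_{m-2})-(\theta'_{m+1}-\theta'_{m+2}),\qquad
(\theta_m-\theta_{m-1})-(\vartheta+\theta'_{m+2}-\theta'_m),\\
(\vartheta+\theta_{m-2}-\theta_m)-(\theta'_m-\theta'_{m+1}).
\end{gather*}
Each bracket lies in $[0,\vartheta]$. So the three terms lie in a closed sector of opening $\vartheta$. This property passes from truncations to general $b$, and it gives
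\begin{equation}\label{sec}
\cos(\vartheta/2)\sum_{l=1}^3|(f_j^*)_l(f_j)_l|\le|A_j| .
\end{equation}
Near the end where $f_j\to h_j$, no component of $f_j$ vanishes, while $f_j^*\ne0$. Thus $A_j\ne0$. The diagonal entries of $\Pi_j$ are the three terms divided by their sum, which gives the assertions on $R$. For $z>0$ we have $w_j\sigma_j>0$, so $\psi$ and $\phi$ are positive for truncations and nonnegative in the limit. Hence $A_j>0$.
\end{proof}

Thus $A_3$ has no zeros in $\Omega_3$, and the zeros of $A_1$ lie in $(\lambda_*,0)$. \emph{These zeros are simple.} Indeed, for very negative $m$ the sum in (\ref{sec}) is nonzero at such a zero, so $|A_1(\lambda)|\ge C^{-1}|\mathrm{Im}\,\lambda|$ nearby. At a zero of $A_1$ the vectors $f_1$ and $f_2$ are nonzero and parallel, by (\ref{cross}).

\begin{proof}[Proof of Theorem \ref{main}(ii)]
If $A_1(\lambda)=0$, the solution $e_1f_1$ is a multiple of $e_2f_2$. By (\ref{S}) it is $O(t^m)$ on $\mathbb Z$ for each $t\in(q,p)$. So $\lambda$ is an eigenvalue.

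Conversely, suppose that $A_1(\lambda)\ne0$ and that $\Psi^m=O((2/3)^m)$ is a solution. Letting $m\to\pm\infty$ shows that $f_1^*\Psi=f_3^*\Psi=0$, so $\Psi$ is a multiple of $e_2f_2$. By (\ref{cross}), $\|f_2\|$ is bounded below. Since $q<\frac23$, letting $m\to-\infty$ forces $\Psi=0$. The eigenvalues are therefore exactly the zeros of the conserved function $A_1$.

They cannot accumulate at $0$. If $t=|\lambda|^{1/3}<\frac12$, then $q<t<p$. For an eigenfunction, the bounded sequence $\chi^m=t^{-m}\psi^m$ satisfies $b^m\chi^m=t(\chi^{m+1}+\chi^{m-2})$, and hence $2t\ge\inf b>0$. So $\lambda_*$ is the only possible accumulation point.

It remains to prove (\ref{reg}). If $c=p$ or $c=q$, then by (\ref{time}) the matrix $B$ annihilates exactly one of the parallel vectors $f_1,f_2$. This is impossible.

Suppose that $q<c<p$, so that $|\lambda|/c^2<1-c$. Let $\psi$ be an eigenfunction at time $n+1$, and put $\hat U^m=c^{-m}|\psi^m|$. Then
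\[
b_{n+1}^m\hat U^m\le c\,\hat U^{m+1}+(1-c)\hat U^{m-2},
\]
with strict inequality for some $m$. For $y=\hat U/U_n$, Eq.~(\ref{tel}) shows that $Fy$ is nondecreasing and not constant. But $\log U_n^m=O(|m|^{1/2})$, so $y\to0$ at both ends. This is a contradiction.

The velocities are distinct by Lemma \ref{speed}.
\end{proof}

At $\lambda=\lambda_i$, Eq.~(\ref{time}) now gives a constant $\kappa_i\ne0$ such that, for all $(n,m)$,
\begin{equation}\label{eta}
f_2=\kappa_ie^{\eta_i}f_1,\qquad
\eta_i(n,m)=k_i(m-v_in)+(\sigma_1-\sigma_2)S_n^m .
\end{equation}

\subsection{The continuous spectrum}

Let $I=[\lambda',\lambda'']\subset\Sigma_j$, where $j=1$ or $3$. Let $T$ be the open isosceles triangle above $I$ with base angles $\pi/12$, and put
\[
\rho(\lambda)=\exp\big(-(\lambda-\lambda')^{-3}-(\lambda''-\lambda)^{-3}\big).
\]
This function is continuous on $\bar T$ and positive in the interior of $I$. On the two upper sides, $|\rho|\le\exp(-C^{-1}(\mathrm{Im}\,\lambda)^{-3})$.

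We use the following standard facts on the Smirnov spaces $E^1(T)$ and $E^2(T)$ \cite[Chapters 2, 3 and 10]{Du}.
\begin{enumerate}
\item[(a)] Through nontangential boundary values, $E^2(T)$ is a closed subspace of $L^2(\partial T)$ with continuous point evaluations. So a bounded sequence that converges pointwise in $T$ converges weakly in $L^2(\partial T)$ to an element of $E^2(T)$. A nonzero element has nonzero boundary values almost everywhere.
\item[(b)] Suppose that $G$ is analytic in $T$ and omits $(-\infty,0]$, and that $\rho^2G$ has boundary values in $L^1(\partial T)$. Then $\rho^2G\in E^1(T)$. This is Smirnov's theorem, applied after a conformal map to the disc, since $\mathrm{Re}\,G^{1/2}>0$.
\item[(c)] Cauchy's formula holds in $E^1(T)$. Hence an element with purely imaginary boundary values on $I$ continues across the interior of $I$ by Schwarz reflection.
\end{enumerate}
The use of truncations and thin triangles below follows work on square-integrable Schr\"odinger potentials \cite{DK,Ki}. For an $L^2$ treatment of scattering relations for Jacobi matrices, see \cite{VY}.

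\begin{lemma}\label{hardy}
For a finite-energy solution, the functions $\rho/A_j$, $\rho f_j/A_j$ and $\rho f_2/A_j$ are bounded in $E^2(T)$, uniformly in $(n,m)$.
\end{lemma}

\begin{proof}
We treat $j=1$. For $j=3$, exchange the indices $1,3$ and the two ends of the lattice. Fix $n$ and replace $b_n$ by a truncation. All the functions involved are then continuous on $\bar T$.

On $I$ we have $h_2=\bar h_1$ and $e_2=\bar e_1$. The vectors $f_3,f_3^*$ are real there, and $A_3>0$. The identity $f_1\times\bar f_1=\Delta f_3^*$ holds for very negative $m$, and the recurrence carries it to all $m$. Comparison with (\ref{cross}) gives
\[
f_2=A_1\bar f_1+\beta f_1,
\]
where $|\beta|$ is independent of $m$. Thus $\det(\bar f_2,f_2,f_3)=(|A_1|^2-|\beta|^2)\Delta A_3$. For large positive $m$ we have $f_3=h_3$ and, by (\ref{cross}), $f_2\in A_3h_2+\mathbb Ch_3$. There the same determinant equals $\Delta A_3^2$. Hence $|A_1|^2-|\beta|^2=A_3$. Expanding $\|f_2\|^2$, we obtain on $I$
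\begin{equation}\label{flux}
|A_1|^2\ge A_3,\qquad
\frac{A_3\|f_1\|^2+\|f_2\|^2}{|A_1|^2}=2\,\mathrm{Re}\,\frac{f_1^Tf_2}{A_1}.
\end{equation}

Next we estimate the functions off the real axis. Put $y=\mathrm{Im}\,\lambda$. The function $\log|w_1/w_2|$ is positive and harmonic in the upper half-plane. By Harnack's inequality, $d_1\ge y/C$ on bounded subsets of it. By (\ref{bound}), $f_1$, $f_2$ and $A_1$ are therefore $O(e^{C/y})$ on bounded sets away from $\lambda_*$ and $0$.

Fix $r$ larger than the height of $T$. For $\lambda\in\bar T\setminus I$, consider the disc of radius $r$ centred at $\mathrm{Re}\,\lambda+\mathrm i(r+y/2)$. On this disc $C/y-\log|A_1|$ is positive and harmonic, by Lemma \ref{sector}. The centres lie in a fixed compact subset of the upper half-plane. For all sufficiently long truncations, $|A_1|$ on that set and $A_3$ on $I$ are at least half of their untruncated values, and those values do not depend on $n$. Harnack's inequality in the disc now gives $|A_1(\lambda)|\ge e^{-C/y^2}$, with $C$ independent of $n$ and of the truncation.

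It follows that $\rho/A_1$, $\rho f_1/A_1$, $\rho f_2/A_1$ and $\rho^2f_1^Tf_2/A_1$ are uniformly bounded on the upper sides of $T$. Apply Cauchy's theorem to the last function and take real parts. By (\ref{flux}), the first three are uniformly bounded in $L^2(I)$, and hence in $E^2(T)$. Fact (a) allows us to remove the truncation.
\end{proof}

In particular, $A_j$, $f_j$ and $f_2$ have finite nonzero boundary values almost everywhere on $\Sigma_j$. Call a finite-energy solution \emph{reflectionless} if, for $j=1$ and $j=3$, the vectors $\bar f_j$ and $f_2$ are parallel almost everywhere on $\Sigma_j$. Since $L$ and $B$ are real there, it is enough to check this at one site.

Let $(n_\nu,m_\nu)$ be a sequence with $|n_\nu|\to\infty$. By Theorem \ref{main}(i), (\ref{bound}) and Montel's theorem, we can pass to a subsequence with the following properties.
\begin{itemize}
\item The translates $u_{n+n_\nu}^{m+m_\nu}$ converge at every site. By Fatou's lemma the limit comes from a finite-energy solution, which we call the \emph{limit state}.
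\item The translated functions $f_j,f_j^*$ converge locally uniformly in $\lambda$, to limits $g_j,g_j^*$.
\item Each $\eta_i(n_\nu,m_\nu)$ converges in $[-\infty,\infty]$.
\item The unit vectors in the direction $(m_\nu,n_\nu)$ converge to some $(\mu_1,\mu_2)$.
\end{itemize}
The limits $g_j,g_j^*$ satisfy (\ref{cross}) and $g_j^*g_j=A_j$ for $j=1,3$, with the original $A_1,A_3$. They are bounded in $m$. By Lemma \ref{jost} they are multiples of the Jost functions of the limit state. In particular, the first projection of the limit state is $g_1g_1^*/A_1$.

\begin{lemma}\label{limit}
The limit state is reflectionless. Its eigenvalues are those $\lambda_i$ for which $\eta_i(n_\nu,m_\nu)$ has a finite limit, and there is at most one of them.
\end{lemma}

\begin{proof}
For $j=1,3$ write $e_j/e_2=\exp(m\Phi_1+n\Phi_2+S_n^m\Phi_3)$, where
\[
\Phi_1=\log\frac{w_j}{w_2},\qquad\Phi_2=\log\frac{w_j-c}{w_2-c},\qquad\Phi_3=\sigma_j-\sigma_2 .
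\]
These functions continue analytically across $\Sigma_j$ and are purely imaginary on it.

The function $\mu_1\Phi_1+\mu_2\Phi_2$ is not constant. To see this, note that $(w,w')=(w_j,w_2)$ moves on the smooth conic $w^2+ww'+w'^2=w+w'$. On this conic the differential $\mu_1d\Phi_1+\mu_2d\Phi_2$ has residue $\mu_1$ at $(0,1)$, because $c\ne0,1$. If it vanished identically, we would have $\mu_1=0$ and $(w-c)/(w'-c)$ would be constant. The conic would then lie in a line.

So $\mu_1\Phi_1'+\mu_2\Phi_2'$ has only isolated zeros on $\Sigma_j$. Let $I$ be a sufficiently short interval about any other point of $\Sigma_j$. By (\ref{S}), the derivative of the exponent at $(n_\nu,m_\nu)$, divided by $(n_\nu^2+m_\nu^2)^{1/2}$, converges uniformly on $\bar T$ to $\mu_1\Phi_1'+\mu_2\Phi_2'$. The imaginary part of this limit has a fixed sign on $\bar T$. Integrating upwards from $I$, we see that one of $e_j/e_2$ and $e_2/e_j$ is bounded by $1$ on $T$ for large $\nu$ and tends to zero pointwise in $T$.

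Suppose that it is $e_j/e_2$. For almost every $\lambda\in I$, the solutions $e_jf_j$ and $e_2f_2$ form a basis of the kernel of the real row $f^*_{4-j}$. The conjugate solution $e_2\bar f_j$ lies in the same kernel. Hence
\begin{equation}\label{scat}
\bar f_j=\alpha f_2+\beta\,\frac{e_j}{e_2}\,f_j,
\end{equation}
with measurable functions $\alpha(\lambda),\beta(\lambda)$ that do not depend on $(n,m)$.

Multiply (\ref{scat}) by $\rho/A_j$. The left side becomes $\bar A_j/A_j$ times the conjugate of $\rho f_j/A_j$. Restrict to a subset of $I$ on which $\alpha$ and $\beta$ are bounded. By Lemma \ref{hardy} and fact (a), every term converges weakly in $L^2$, and the last term tends to zero. Such subsets exhaust $I$ up to a null set, so $\bar g_j=\alpha g_2$ almost everywhere on $I$.

If instead $e_2/e_j$ tends to zero, exchange the indices $j$ and $2$ in (\ref{scat}). In either case $\bar g_j$ and $g_2$ are parallel, and they are nonzero almost everywhere. So the limit state is reflectionless.

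Its eigenvalues are the poles of $g_1g_1^*/A_1$ in $(\lambda_*,0)$. Since the zeros of $A_1$ are simple, these are the $\lambda_i$ at which $g_1\ne0$ and $g_1^*\ne0$. We now use (\ref{eta}).

If $\eta_i\to+\infty$, then $g_1(\lambda_i)=0$. If $\eta_i\to-\infty$, then $g_2(\lambda_i)=0$, and so $g_1^*(\lambda_i)=0$ by (\ref{cross}).

If the limit is finite, $g_2(\lambda_i)$ is a nonzero constant times $g_1(\lambda_i)$. They cannot both vanish, because $g_1\times g_2=\Delta A_1g_3^*$ has only a simple zero. So both are nonzero, and $g_2=\Delta g_3^*\times g_1^*$ shows that $g_1^*(\lambda_i)\ne0$.

Finally, by (\ref{S}), a finite limit forces $m_\nu/n_\nu\to v_i$. This can happen for at most one $i$.
\end{proof}

\subsection{The reflectionless solutions}

\begin{lemma}\label{rigid}
A reflectionless finite-energy solution without eigenvalues is the vacuum. One with exactly one eigenvalue is a one-soliton solution belonging to that eigenvalue.
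\end{lemma}

\begin{proof}
It suffices to identify $b=b_0$. Let $R_j^m(\lambda)$ be the $(1,1)$ entry of $\Pi_j$ at the site $m$.

\emph{Step 1: continuation across the cuts.}
On $I\subset\Sigma_1$ we have $\bar f_1=\alpha f_2$, with $\alpha$ independent of $m$. Let $m\to-\infty$ along a subsequence on which $f_2$ converges locally uniformly to some $g$. The weak-limit argument used for (\ref{scat}) gives $h_2=\alpha g$. On the other hand, (\ref{cross}) gives
\[
h_1\times g=\Delta A_1h_3^*=A_1\,h_1\times h_2 .
\]
Hence $\alpha=1/A_1$, and $\rho f_1\in L^2(I)$ by Lemma \ref{hardy}. Since
\[
\Pi_1=\frac{f_1\,(f_2\times f_3)}{\Delta A_1A_3},
\]
we get $\rho^2\Pi_1\in L^1(I)$. By Lemma \ref{sector} and fact (b), applied to $G=1+R_1^m$, we have $\rho^2R_1^m\in E^1(T)$.

On $I$, conjugation exchanges the lines spanned by $f_1$ and $f_2$ and fixes the line spanned by $f_3$. So $\bar\Pi_1=\Pi_2$, which means that $2R_1^m+R_3^m-1$ is purely imaginary. The function $R_3^m$ is analytic near $I$. By fact (c), $R_1^m$ and $R_2^m$ continue into each other across $\Sigma_1$. In the same way $R_3^m$ and $R_2^m$ continue into each other across $\Sigma_3$. The roots $w_j$ are exchanged in the same manner. Therefore
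\[
R^m(w_j(\lambda))=R_j^m(\lambda),\qquad j=1,2,3,
\]
defines a single-valued function of $w$. It is meromorphic outside $\{0,1,\infty,\frac23,-\frac13\}$. Its only possible poles there are simple ones at the points $p,q$ belonging to the eigenvalue.

\emph{Step 2: $R^m$ is rational.}
Lemma \ref{sector} gives $|R^m|\le C/|\sin\arg\lambda|$.

A function $G$ that is analytic in a punctured disc and satisfies $|G(\zeta)|\le C/|\sin(l\arg\zeta)|$, with $l$ a positive integer, has a removable singularity. Indeed, the mean of the subharmonic function $|G|^{1/2}$ over the disc of radius $|\zeta|/2$ about $\zeta$ is bounded independently of $\zeta$.

Using local coordinates with $\lambda=\zeta^2$, $\zeta$ and $\zeta^{-3}$, we conclude that $R^m$ is regular at $w=0$, $1$ and $\infty$. It is regular at $-\frac13$, because $R_3^m$ is bounded near $\lambda_*$. At $w=\frac23$ put $\lambda-\lambda_*=\zeta^2$ and take $G=\zeta^2R^m$. This shows that the pole has order at most two. Since $R_1^m+R_2^m=1-R_3^m$ is bounded there, the order is at most one.

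For $\lambda>0$ we have $R_1^m=\lambda\psi^{m-2}\phi^{m+1}/A_1$, with $\psi,\phi\ge0$ as in Lemma \ref{sector}. Also $\psi^{m+1}\ge b^m\psi^m$ and $\psi^{m+1}\phi^{m+1}\le A_1$. Hence $0\le R_1^m\le C\lambda$, and $R^m(1)=0$. The identity $\sum_jR_j^m=1$ then gives $R^m(0)=\frac12$ and $R^m(\infty)=\frac13$. These three values and the possible poles force
\begin{equation}\label{R}
R^m(w)=\frac{w-1}{3w-2}\Big(1+\frac{\gamma_mw}{D}\Big),\qquad D=(w-p)(w-q),
\end{equation}
with real $\gamma_m$. If there is no eigenvalue, the term with $\gamma_m$ is absent. Otherwise $\gamma_m$ is a fixed multiple of $(f_1)_1(f_1^*)_1$ at the eigenvalue. By (\ref{eta}) and (\ref{cross}), $\gamma_m\to0$ as $m\to-\infty$.

\emph{Step 3: recovery of $b$.}
Each $\Pi_j$ is the product of a column solution and a row solution whose pairing is $1$. By (\ref{adj}), its diagonal entries are
\[
\lambda\psi^{m-2}\phi^{m+1}=R^m,\qquad\lambda\psi^{m-1}\phi^{m+2}=R^{m+1},\qquad
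\psi^m\phi^m=1-R^m-R^{m+1}.
\]
Multiplying (\ref{lax}) by $\phi^{m+1}$ gives $b^m\psi^m\phi^{m+1}=1-R^m-R^{m+1}-R^{m+2}$. With (\ref{R}) we obtain
\begin{equation}\label{ratio}
\frac{\psi^{m+1}}{\psi^m}
=b^mw\,\frac{D-(\gamma_{m+1}+\gamma_{m+2})(w-1)}{D-(\gamma_m+\gamma_{m+1}+\gamma_{m+2})\,w(w-1)} .
\end{equation}
Without an eigenvalue this ratio is $b^mw$. Equation (\ref{lax}) then gives $b^mb^{m-1}b^{m-2}=1$. So $b$ has period three and tends to $1$, and hence $b=1$.

Suppose now that there is one eigenvalue. Choose real rational functions $\psi^m(w)$ with the ratios (\ref{ratio}). They solve (\ref{lax}). After multiplication by a common factor, the vector $\Psi^0$ is finite and nonzero at every $w\in\mathbb C\setminus\{0,1\}$. The same then holds for every $\Psi^m$, since $\det L=\lambda$.

Fix small discs about $p$ and $q$. For all sufficiently negative $m$, each quadratic in (\ref{ratio}) has exactly one zero in each disc. For such $m$ we count the zeros of $\psi^m$ in $\mathbb C\setminus\{0,1\}$.
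\begin{itemize}
\item There are none outside the discs, since by (\ref{ratio}) such a zero would be shared by $\psi^{m-1}$ and $\psi^{m-2}$.
\item There are none in the disc about $p$, where $\Psi^m$ is parallel to $f_1$ and $f_1$ is close to $h_1$.
\item There is at most one, counted with multiplicity, in the disc about $q$. There the third column of $\Pi_2$ is $\phi^m\Psi^m$, and its only possible pole is a simple one at $q$. So $(w-q)\phi^m$ is analytic, and $\psi^m$ divides $(w-q)(1-R^m-R^{m+1})$. The last function has exactly one zero in the disc.
\end{itemize}

For the same $m$, the ratio $\psi^{m+1}/(w\psi^m)$ is finite and nonzero at $w=0,1,\infty$. Multiply all the $\psi^m$ by suitable fixed powers of $w$ and $w-1$. Then the functions $P_m=w^{-m}\psi^m$ are, for these $m$, polynomials of one common degree, which is at most one. They satisfy
\begin{equation}\label{P}
wP_{m+1}=b^mP_m+(w-1)P_{m-2}.
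\end{equation}
By (\ref{ratio}), $P_{m+1}/P_m$ is finite at $w=0$ for every $m$. Induction with (\ref{P}) therefore shows that all the $P_m$ are polynomials of that degree, and that their leading coefficients have period three. The ratio of consecutive leading coefficients tends to $1$ as $m\to-\infty$. So these coefficients are equal, and we take them to be $1$.

At the eigenvalue $f_1$ and $f_2$ are parallel. Hence $p^mP_m(p)=Kq^mP_m(q)$ for all $m$, with a real constant $K\ne0$. This excludes degree zero, so $P_m=w-\beta_m$. For $\tau^m=p^m-Kq^m$ the relation reads $\tau^{m+1}=\beta_m\tau^m$. Two consecutive $\tau^m$ cannot vanish, so none vanishes. Setting $w=0$ in (\ref{P}), we find
\[
b^m=\frac{\beta_{m-2}}{\beta_m}=\frac{\tau^{m-1}\tau^m}{\tau^{m-2}\tau^{m+1}} .
\]
If $K>0$, then $\tau$ changes sign exactly once, say between $m$ and $m+1$, and this makes $b^m<0$. So $K<0$. By (\ref{tau}), $b$ belongs to a one-soliton solution.
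\end{proof}

\subsection{The long-time asymptotics}

\begin{proof}[Proof of Theorem \ref{main}(iii)]
By (\ref{S}),
\[
|\eta_i(n,m)-\eta_i(n,m')-k_i(m-m')|\le C_i|m-m'|^{1/2}.
\]
So we can choose integers $m_i(n)$ for which $\eta_i(n,m_i(n))$ is bounded. Along any sequence, $\eta_i(n,m)$ is then bounded if and only if $m-m_i(n)$ is bounded. The second estimate in (\ref{S}) gives $m_i(n)=v_in+O(|n|^{1/2})$.

Lemmas \ref{limit} and \ref{rigid} describe every limit state. It is a soliton with eigenvalue $\lambda_i$ if $m_\nu-m_i(n_\nu)$ is bounded, and it is the vacuum if this happens for no $i$.

Consider the sequences $(\log u_n^{m_i(n)+m})_{m\in\mathbb Z}$, with a metric that induces pointwise convergence. They lie in a compact space. Their limit points as $|n|\to\infty$ form a compact set of profiles $(Q_i(m-\xi))_{m\in\mathbb Z}$. This set does not contain the zero sequence, so the values of $\xi$ that occur are bounded. Let $\xi_i(n)-m_i(n)$ be the parameter $\xi$ of a nearest point of this set. Then
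\begin{equation}\label{loc}
\log u_n^m-Q_i(m-\xi_i(n))\to0
\quad\text{if $|n|\to\infty$ and $m-m_i(n)$ is bounded.}
\end{equation}

Choose $(n_\nu,m_\nu)$ realizing the upper limit in (\ref{res}), and pass to a subsequence as before. If $m_\nu-m_i(n_\nu)$ is bounded for some $i\le N$, the other terms of the sum tend to zero, and the limit is zero by (\ref{loc}). Otherwise the whole sum tends to zero, while $\log u_{n_\nu}^{m_\nu}$ tends to zero or to a value of some $Q_i$ with $i>N$. This proves (\ref{res}).

If there are infinitely many eigenvalues, then $p_i,q_i\to\frac23$. Hence $k_i\to0$ and $v_i\to2/(3c-2)$, and the right side of (\ref{res}) tends to zero.
\end{proof}

\noindent\textbf{Remark 1:}\\
A finite-energy solution satisfies $\sup_m|u_n^m-1|\to0$ if and only if $b_0$ has no eigenvalue. Also, a finite-energy solution with $u_{n+n_0}^{m+m_0}=u_n^m$ for some $n_0\ne0$ is its own limit state, so it is the vacuum or a single soliton. Thus there are no standing or travelling breathers.

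\medskip
\noindent\textbf{Remark 2:}\\
The determinants of \cite{MK} admit complex wave numbers and rows with three entries. In the continuous case such rows describe Y-shaped resonances, and a regular solution can contain one of them \cite{HKL}. By Theorem \ref{main}, a finite-energy solution of Eq.~(\ref{bsq}) contains the same solitons as $n\to-\infty$ and as $n\to+\infty$. So no such solution, determinantal or not, shows fusion or fission.

\section{Conclusion}

We have shown that the discrete potential BSQ equation has a unique global finite-energy solution for every admissible initial state, and that each such solution resolves into solitons uniformly on the lattice. The solitons found by Maruno and Kajiwara with two positive roots of (\ref{curve}) are therefore the only waves that persist. Which of them appear is read off from the eigenvalues of the initial state.

Several questions remain. The proof gives no decay rate for the remainder, and it does not decide for which data the phases $\xi_i(n)-v_in$ converge. It does not cover $2\delta_1+\delta_2=0$, where $c$ is a ramification point of (\ref{curve}). It would also be of interest to treat the higher reductions of the Hirota--Miwa equation, and to follow the resolution through the ultradiscrete limit of \cite{MK}.

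\begin{thebibliography}{99}
\bibitem{MK} K. Maruno and K. Kajiwara, \emph{The discrete potential Boussinesq equation and its multisoliton solutions}, Appl. Anal. 89 (2010), 593--609; arXiv:0908.1800.
\bibitem{NPCQ} F.W. Nijhoff, V.G. Papageorgiou, H.W. Capel and G.R.W. Quispel, \emph{The lattice Gel'fand--Dikii hierarchy}, Inverse Problems 8 (1992), 597--621.
\bibitem{HZ} J. Hietarinta and D.-J. Zhang, \emph{Multisoliton solutions to the lattice Boussinesq equation}, arXiv:0906.3955.
\bibitem{HKL} S. Huang, Y. Kodama and C. Li, \emph{Non-crossing permutations for the KP solitons under the Gel'fand--Dickey reductions and the vertex operators}, arXiv:2407.01900.
\bibitem{CL} C. Charlier and J. Lenells, \emph{The soliton resolution conjecture for the Boussinesq equation}, arXiv:2303.10485.
\bibitem{KT} H. Kr\"uger and G. Teschl, \emph{Long-time asymptotics of the Toda lattice for decaying initial data revisited}, Rev. Math. Phys. 21 (2009), 61--109.
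\bibitem{GGM} L. Gassot, P. G\'erard and P.D. Miller, \emph{A proof of the soliton resolution conjecture for the Benjamin--Ono equation}, arXiv:2601.10488.
\bibitem{BJ} S. Butler and N. Joshi, \emph{An inverse scattering transform for the lattice potential KdV equation}, Inverse Problems 26 (2010), 115012.
\bibitem{Re} C. Remling, \emph{The absolutely continuous spectrum of Jacobi matrices}, Ann. of Math. 174 (2011), 125--171.
\bibitem{Su} Yu.B. Suris, \emph{Integrable discretizations of the Bogoyavlensky lattices}, J. Math. Phys. 37 (1996), 3982--3996.
\bibitem{BL} Z. Benzaid and D.A. Lutz, \emph{Asymptotic representation of solutions of perturbed systems of linear difference equations}, Stud. Appl. Math. 77 (1987), 195--221.
\bibitem{DTT} P. Deift, C. Tomei and E. Trubowitz, \emph{Inverse scattering and the Boussinesq equation}, Comm. Pure Appl. Math. 35 (1982), 567--628.
\bibitem{HL} O.J. Heilmann and E.H. Lieb, \emph{Theory of monomer-dimer systems}, Comm. Math. Phys. 25 (1972), 190--232.
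\bibitem{CS} M. Chudnovsky and P. Seymour, \emph{The roots of the independence polynomial of a clawfree graph}, J. Combin. Theory Ser. B 97 (2007), 350--357.
\bibitem{AKS} A.I. Aptekarev, V.A. Kalyagin and E.B. Saff, \emph{Higher-order three-term recurrences and asymptotics of multiple orthogonal polynomials}, Constr. Approx. 30 (2009), 175--223.
\bibitem{Du} P.L. Duren, \emph{Theory of $H^p$ Spaces}, Academic Press, New York, 1970.
\bibitem{DK} P. Deift and R. Killip, \emph{On the absolutely continuous spectrum of one-dimensional Schr\"odinger operators with square summable potentials}, Comm. Math. Phys. 203 (1999), 341--347.
\bibitem{Ki} R. Killip, \emph{Perturbations of one-dimensional Schr\"odinger operators preserving the absolutely continuous spectrum}, Int. Math. Res. Not. (2002), 2029--2061.
\bibitem{VY} A. Volberg and P. Yuditskii, \emph{On the inverse scattering problem for Jacobi matrices with the spectrum on an interval, a finite system of intervals or a Cantor set of positive length}, Comm. Math. Phys. 226 (2002), 567--605.
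\end{thebibliography}

\end{document}
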